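\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\V}{\mathcal V}
\newcommand{\Cc}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\mathbf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}
\title{\bf On the initial regularity needed in the $C^\infty$ reflection principle for CR mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a CR mapping between strongly pseudoconvex hypersurfaces in $\C^{n+1}$ and $\C^{n+k}$ is smooth on a dense open set if it is of class $C^s$ with $s>m/2$, where $\binom{n+m}{m}\ge n+k$. This replaces the usual $k$ derivatives by $O(k^{1/n})$, and there is a version for abstract CR manifolds. The order of growth is optimal up to a factor $\log k$, even for spheres. In particular, for every $s$ there are nonrational proper holomorphic maps between balls that are $C^s$ up to the boundary. We also show that the dense open set cannot be replaced by the whole manifold.
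\end{abstract}

\section{Introduction}

This paper concerns the number of derivatives that a CR mapping of positive codimension must have in order to be smooth. Berhanu and Xiao [BX1] proved the following theorem. Let $M$ be an abstract CR manifold of CR dimension $n$ whose Levi form is nonzero at every nonzero characteristic covector, and let $M'\subset\C^{n+k}$ be a strongly pseudoconvex hypersurface. Then a CR mapping $M\to M'$ of class $C^k$, with differential injective on the CR bundle, is smooth on a dense open set.

The hypothesis $C^k$ goes back to the analyticity and rationality theorems of Forstneri\v c [Fr1] and Huang [Hu1]. Later work has treated much more general targets; see Berhanu--Xiao [BX2], Lamel--Mir [LM2], [LM3] and Greilhuber--Lamel [GL]. There too the initial regularity grows linearly with the codimension. Better bounds are known for spheres in low codimension: a proper map $\B^{n+1}\to\B^N$ is rational if it is $C^2$ up to the boundary and $N\le 2n$ (Huang [Hu2]), or $C^3$ up to the boundary and $N\le\binom{n+2}2$ (Huang--Ji--Xu [HJX]). Some regularity is necessary, by examples of L\o w [Lo], Forstneri\v c [Fr2], Dor [Do], Hakim [Ha] and Stens\o nes [Ste]. These examples are continuous or H\"older continuous, and we know of no earlier one of class $C^1$. Two natural questions therefore remained. Does some fixed regularity suffice in all codimensions? Does smoothness hold at every point?

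We answer both negatively and find the correct exponent in the first. Theorem 2.1 lowers the regularity in [BX1] from $k$ to any $s>k/2$ in general, and to $O(k^{1/n})$ when $M$ is a strongly pseudoconvex hypersurface. Theorem 2.3 gives nowhere smooth maps between spheres with $c_nk^{1/n}/\log k$ derivatives. Theorem 2.5 gives maps of arbitrary finite smoothness with an isolated singular point when $k\ge n+2$. We do not remove the factor $\log k$, and we do not decide whether singular points can occur when $2\le k\le n+1$.

The proof of Theorem 2.1 uses the spaces spanned by CR derivatives of the gradient of a defining function, as in [La] and [BX1]. The earlier proofs wait until these spaces stop growing. We show that a single linear relation among the derivatives already forces smoothness. Two classical ideas are used: Bony's paralinearization [Bo], and Stein's observation [St] that a complex tangential derivative of a holomorphic function costs only half a derivative. Theorem 2.3 is proved by adding terms of increasing frequency in orthogonal directions, as in Nash [Na], [Lo] and [Fr2], but with errors exponentially small in the desired regularity. Multiplication by high powers of $|z|^2$, which we use to correct the errors, is familiar from Catlin--D'Angelo [CD].

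Section 2 states the results and proves a preliminary lemma. Sections 3, 4 and 5 contain the proofs of Theorems 2.1, 2.3 and 2.5. In an appendix we show that between real analytic hypersurfaces the mapping is analytic at every point near which it is smooth.

\section{Statements of the results and the proof of a preliminary lemma}

Let $(M,\V)$ be a smooth abstract CR manifold of CR dimension $n\ge1$ and arbitrary CR codimension. Let $T^0\subset T^*M$ be the annihilator of $\V$. The Levi form at $\sigma\in T^0$ is $\mathcal L_\sigma(L,L')=\frac1{2i}\<\sigma,[L,\overline{L'}]\>$. For $1\le\nu\le n$ consider the condition
\begin{equation}\label{levi}
\text{if $\sigma\in T^0\setminus0$ and $\mathcal L_\sigma$ is semidefinite, then $\operatorname{rank}\mathcal L_\sigma\ge\nu$.}
\end{equation}
For $\nu=1$ this is the hypothesis of [BX1]. A strongly pseudoconvex hypersurface satisfies it with $\nu=n$. We write $C^s$ for the local H\"older classes, and we understand the CR equations in the sense of distributions.

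\begin{theorem}\label{A}
Let $(M,\V)$ satisfy \eqref{levi}, and let $M'\subset\C^{n+k}$, $k\ge1$, be a smooth strongly pseudoconvex hypersurface. Let $m$ be a positive integer with
\[
\binom{\nu+m}{m}\ge\nu+k .
\]
Let $F:M\to M'$ be a CR mapping of class $C^s$ with $s>m/2$. If $\nu<n$, assume also that $dF$ is injective on $\V$. Then $F$ is $C^\infty$ on a dense open subset of $M$.
\end{theorem}

One can always take $m=k$. One can also take any $m\ge(\nu!(\nu+k))^{1/\nu}$. The restriction of $dF$ to $\V$ is defined and continuous even for $1/2<s<1$, by Lemma \ref{half} below.

Forstneri\v c [Fr1, Theorem 1.4] proved that a smooth CR mapping from an open piece of a sphere of positive CR dimension into a sphere is rational. This gives the second assertion of the next corollary.

\begin{corollary}\label{cor}
Let $\binom{n+m}m\ge N\ge n+1$ and $s>m/2$. Every CR mapping of class $C^s$ between smooth strongly pseudoconvex hypersurfaces in $\C^{n+1}$ and $\C^N$ is smooth on a dense open set. Every proper holomorphic map $\B^{n+1}\to\B^N$ that is $C^s$ up to an open piece of the boundary is rational.
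\end{corollary}

For example, any $s>1$ suffices in the range $N\le\binom{n+2}2$ of [HJX]. From now on $S$ denotes the unit sphere in $\C^{n+1}$.

\begin{theorem}\label{B}
For each $n\ge1$ there is a constant $C_n$ with the following property. Let $m$ be a sufficiently large even integer, $s=\frac m2+\frac14$, and $N\ge C_n(m\log m)^n$. Then there is a proper holomorphic map $F:\B^{n+1}\to\B^N$ of class $C^s(\overline{\B^{n+1}})$ whose restriction to $S$ is an immersion and is not of class $C^{s'}$ on any nonempty open subset of $S$, for any $s'>s$. In particular, $F$ is not rational.
\end{theorem}

Taking $m$ to be a small multiple of $k^{1/n}/\log k$, we obtain the order of growth.

\begin{corollary}
Let $s^*(n,k)$ be the infimum of the exponents $s$ such that every $C^s$ CR mapping between smooth strongly pseudoconvex hypersurfaces in $\C^{n+1}$ and $\C^{n+k}$ is smooth on a dense open set. There are $c_n,c_n'>0$ such that for all large $k$,
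\[
c_n\frac{k^{1/n}}{\log k}\le s^*(n,k)\le c_n'\,k^{1/n}.
\]
The same bounds hold for the boundary regularity that forces proper maps $\B^{n+1}\to\B^{n+k}$ to be rational.
\end{corollary}

The case $\nu=1$ of Theorem \ref{A} is also optimal up to a logarithm, for every $n$. For $n\ge2$, take $M=S^3\times S^{2n-1}$ and the map $2^{-1/2}(F,\mathrm{id})$, where $F$ is given by Theorem \ref{B} on $S^3$.

\begin{theorem}\label{Cthm}
For all integers $n,r\ge1$ there are a compact smooth strongly convex hypersurface $M'\subset\C^{2n+2}$ and a CR embedding $F:S\to M'$ of class $C^r$ that is smooth except at one point, near which it is not $C^{r+2}$.
\end{theorem}

We use the following microlocal result.

\begin{theorem}[{[BX1, Theorem 2.9]}]\label{micro}
If $\mathcal L_\sigma$ has a negative eigenvalue, then $\sigma\notin\WF(u)$ for every CR distribution $u$.
\end{theorem}

Work in a coordinate patch with a basis $L_1,\dots,L_n$ of $\V$. A \emph{word} is a product of the fields $L_j,\overline L_j$. For real $t$, let $\Cc^t$ consist of the distributions that lie locally in the H\"older--Zygmund class of every order $t'<t$. Given a point $p$, a cutoff $\chi$ equal to $1$ near $p$, and a test function $\psi$ vanishing near $0$, put
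\[
u_\lambda=\psi(D/\lambda)(\chi u),\qquad\lambda\ge1 .
\]
In this section and the next, $O(\lambda^a)$ means a bound by $C_\delta\lambda^{a+\delta}$ for every $\delta>0$, uniformly on a neighborhood of $p$. We recall the following from Littlewood--Paley theory. One has $u\in\Cc^t$ near $p$ if and only if $u_\lambda=O(\lambda^{-t})$ for all $\psi$ supported in $1/2\le|\xi|\le2$. In that case, for a smooth differential operator $P$ of order $l$,
\begin{equation}\label{LP}
P(u_\lambda)=O(\lambda^{l-t}),\qquad (Pu)_\lambda=P(u_\lambda)+O(\lambda^{l-1-t}).
\end{equation}

\begin{lemma}\label{half}
If $u\in\Cc^s$ is CR and $W$ is a word of length $l$, then $Wu\in\Cc^{s-l/2}$.
\end{lemma}

\begin{proof}
Assume the assertion for lengths at most $l$. Put $v=Wu$ and $t=s-l/2$. We have $L_jv=[L_j,W]u$. Moving commutators to the left writes this as a sum of terms $XW'u$, where $X$ is a smooth vector field and $W'$ is a word of length at most $l-1$. Hence $L_jv\in\Cc^{t-1/2}$.

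It remains to treat $\overline L_jv$. Restrict $v_\lambda$ to the real affine plane through a point $x$ spanned by the real and imaginary parts of $L_j(x)$. Use a complex coordinate $\zeta$ on it, centered at $x$, with $\partial_{\bar\zeta}=L_j(x)$. By \eqref{LP}, $\partial_{\bar\zeta}v_\lambda=O(\lambda^{1/2-t})$ on $|\zeta|\le R=\lambda^{-1/2}$. For $R'\le R/2$, the Cauchy--Green formula gives
\[
|\partial_\zeta v_\lambda(0)|\le C\Big(R^{-1}\sup|v_\lambda|+\log\frac R{R'}\,\sup|\partial_{\bar\zeta}v_\lambda|+R'\sup|\nabla^2v_\lambda|\Big).
\]
Take $R'=\lambda^{-2}$. Then $\overline L_jv_\lambda=O(\lambda^{1/2-t})$, and \eqref{LP} gives $\overline L_jv\in\Cc^{t-1/2}$.
\end{proof}

\section{Proof of Theorem 2.1}

Suppose $F\in\Cc^s$ with $s>m/2$. By Lemma \ref{half}, words of length at most $m$ applied to $F$ or $\overline F$ give H\"older continuous functions. By Friedrichs' lemma, the product and chain rules hold for these derivatives. The letter $\ve$ denotes a positive number that may decrease from line to line and depends only on the exponents involved, hence ultimately only on $s$ and $m$.

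The first lemma is a form of paralinearization. In it a complex variable and its conjugate count as separate variables, and subscripts on $G$ denote Wirtinger derivatives.

\begin{lemma}\label{lin}
Let $w=(w_a)$ with $w_a\in\Cc^{t_a}$, $t_a>0$. Let $G$ be smooth near $w(p)$, and let $t>0$. Assume that $t_a+t_b>t$ whenever $G_{ab}\not\equiv0$. Assume also that whenever $G_a\not\equiv0$, either $t_a\ge t$ or $\WF(w_a)|_p$ misses $\operatorname{supp}\psi$. Then
\[
G(w)_\lambda=\sum_aG_a(w)\,(w_a)_\lambda+O(\lambda^{-t-\ve}).
\]
\end{lemma}

\begin{proof}
Localize, put $\mu=\lambda^{1-\delta}$, and write $w=w'+w''$, where $w'$ is a smooth truncation of $w$ to frequencies at most $\mu$. Then $w_a''=O(\mu^{-t_a})$ and $\partial^\gamma w'=O(\mu^{|\gamma|})$. For small $\delta>0$, Taylor's formula gives
\[
G(w)=G(w')+\sum_aG_a(w')w_a''+O(\lambda^{-t-\ve}).
\]
Integration by parts shows that $G(w')_\lambda=O(\lambda^{-\infty})$. Expanding $G_a(w')$ inside the convolution gives, for every $J$,
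\[
(G_a(w')w_a'')_\lambda=\sum_{|\gamma|<J}\frac{D^\gamma(G_a(w'))}{\gamma!\,\lambda^{|\gamma|}}\,(\partial^\gamma\psi)(D/\lambda)(\chi w_a)+O(\lambda^{-\delta J}).
\]
By hypothesis the last factor in each term is $O(\lambda^{-t})$. So the terms with $\gamma\ne0$ are $O(\lambda^{-t-\delta})$. In the term with $\gamma=0$ we may replace $G_a(w')$ by $G_a(w)$ at a cost $O(\lambda^{-t-\ve})$.
\end{proof}

The second lemma lets us differentiate an estimate without differentiating its coefficients.

\begin{lemma}\label{diff}
Let each $u_a$ be a word of length $l$ applied to a component of $F$, and let $c_a\in\Cc^{s-m/2}$. If $\sum c_a(u_a)_\lambda=O(\lambda^{l/2-s-\ve})$, then for $X=L_j$ or $\overline L_j$,
\[
\sum c_a(Xu_a)_\lambda=O(\lambda^{(l+1)/2-s-\ve'}),
\]
where $\ve'=\frac12\min(\ve,\delta/2)$ and $\delta=\min(1,s-m/2)$.
\end{lemma}

\begin{proof}
We may replace $X$ by the real or imaginary part of $L_j$. Let $x_\tau$ be its integral curve through $x$. By \eqref{LP} and Lemma \ref{half},
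\[
\tau\,(Xu_a)_\lambda(x)=(u_a)_\lambda(x_\tau)-(u_a)_\lambda(x)+O\big((\tau+\tau^2\lambda)\lambda^{l/2-s}\big).
\]
Multiply by $c_a(x)$, sum, and use the hypothesis at $x$ and at $x_\tau$. The result is
\[
\tau\sum c_a(Xu_a)_\lambda=O\big((\lambda^{-\ve}+\tau^\delta+\tau^2\lambda)\lambda^{l/2-s}\big).
\]
Now take $\tau=\lambda^{-1/2-\ve'}$.
\end{proof}

Shrink the patch so that $M'$ has a strictly plurisubharmonic defining function $\rho$ near its image. Put
\[
b=\rho_{\overline Z}(F,\overline F)\in\C^{n+k}\setminus0,\qquad H=\big(\rho_{\overline Z_iZ_j}(F,\overline F)\big)>0 .
\]
We write $\<\cdot,\cdot\>$ for the Hermitian product. Differentiation gives $\<\overline L_jF,b\>=0$ and $\overline L_jb=H\overline L_jF$. If $dF$ is injective on $\V$, then $b,\overline L_1b,\dots,\overline L_nb$ are independent. Indeed, let $\xi=\sum c_j\overline L_jF$. Pairing a relation $c_0b+H\xi=0$ with $\xi$ gives $\xi=0$.

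For each $I\subset\{1,\dots,n\}$ with $\nu$ elements, form the following list, ordered by length:
\begin{equation}\label{list}
b;\qquad\overline L_1b,\dots,\overline L_nb;\qquad\overline L^\alpha b\quad(\alpha\in\mathbb N^I,\ 2\le|\alpha|\le m).
\end{equation}
It has $n-\nu+\binom{\nu+m}m\ge n+k$ entries. The ranks of the initial segments of these finitely many lists are lower semicontinuous. They are therefore locally constant on a dense open subset $\Omega$ of the patch.

\begin{theorem}\label{gain}
If $F\in\Cc^s$ on $\Omega$ and $s>m/2$, then $F\in\Cc^{s+\ve}$ on $\Omega$, where $\ve>0$ depends only on $s$ and $m$.
\end{theorem}

\begin{proof}
Fix $p\in\Omega$ and a covector $\sigma\ne0$ at $p$. By a partition of unity, it suffices to prove $F_\lambda=O(\lambda^{-s-\ve})$ when $\psi$ is supported close to $\sigma$. We may assume $\sigma\in\WF(F)$.

Then $\sigma\in T^0$. By Theorem \ref{micro} and \eqref{levi}, $\mathcal L_\sigma$ is positive semidefinite of rank at least $\nu$. This has two consequences. First, $-\sigma\notin\WF(F)$, so $\overline F$ and all its derivatives are microlocally smooth at $\sigma$. Second, some principal $\nu\times\nu$ minor of $\mathcal L_\sigma$ is positive. We fix $I$ so that $\mathcal L_\sigma$ is definite on the span of the $L_i$, $i\in I$.

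\medskip
\emph{Step 1: the reflection identities.} For $|\beta|\le m$, the identity $L^\beta\rho(F,\overline F)=0$ has the form $G(F,\overline F,(L^\gamma\overline F)_\gamma)=0$. Here $G$ is polynomial in the derivatives, and the orders $|\gamma|$ in each monomial add up to at most $m$. Since $LF=0$, the derivative of $G$ in the variable $F_j$ is $L^\beta\rho_{Z_j}(F,\overline F)$. Lemma \ref{lin} applies with $t=s$, because $2s-m/2>s$. It gives
\begin{equation}\label{refl}
\<F_\lambda,\overline L^\beta b\>=O(\lambda^{-s-\ve}),\qquad|\beta|\le m .
\end{equation}
If the entries of \eqref{list} are independent at $p$, they span $\C^{n+k}$ and we are done.

\medskip
\emph{Step 2: a relation.} Otherwise let $\overline L^{\alpha_0}b$ be the first entry that depends on its predecessors $\overline L^\beta b$, $\beta\in\mathcal B$. Put $l=|\alpha_0|\ge1$ and $t=s-l/2>0$. If $\nu<n$ then $l\ge2$, so in all cases the entries of length $l$ have indices in $\mathbb N^I$. Since $p\in\Omega$, near $p$ we have
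\[
\overline L^{\alpha_0}b=\sum_{\beta\in\mathcal B}c_\beta\overline L^\beta b .
\]
The $c_\beta$ are smooth functions of the vectors involved, so $c_\beta\in\Cc^t$.

Let $\pi(x)$ be the orthogonal projection onto the complement of the span of the $\overline L^\beta b(x)$, $\beta\in\mathcal B$. Apply Lemma \ref{lin} to the relation, and then apply $\pi$. The terms $(c_\beta)_\lambda\overline L^\beta b$ disappear, and
\[
\pi\Big((\overline L^{\alpha_0}b)_\lambda-\sum_{\beta\in\mathcal B} c_\beta(\overline L^\beta b)_\lambda\Big)=O(\lambda^{-t-\ve}).
\]
For $|\beta|<l$ we have $\overline L^\beta b\in\Cc^{t+1/2}$. For $|\beta|=l$ we have $\overline L^\beta b-H\overline L^\beta F\in\Cc^{t+1/2}$, and $H\in\Cc^{t+1/2}$. Another use of Lemma \ref{lin} therefore gives
\[
\pi Hw=O(\lambda^{-t-\ve}),\qquad w=\sum_{\alpha\in\mathbb N^I,\,|\alpha|=l}\gamma_\alpha(\overline L^\alpha F)_\lambda ,
\]
with $\gamma_\alpha\in\Cc^t$ and $\gamma_{\alpha_0}=1$.

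On the other hand, $l$ applications of Lemma \ref{diff} to \eqref{refl} give $(1-\pi)w=O(\lambda^{-t-\ve})$. Since
\[
\<Hw,w\>=\<\pi Hw,w\>+\<Hw,(1-\pi)w\>
\]
and $H>0$, we conclude that $w=O(\lambda^{-t-\ve})$.

\medskip
\emph{Step 3: an elliptic equation.} Apply Lemma \ref{diff} another $l$ times to obtain
\begin{equation}\label{ell}
\sum_{\alpha,\beta}\gamma_\alpha\overline{\gamma_\beta}\,(L^\beta\overline L^\alpha F)_\lambda=O(\lambda^{l-s-\ve}).
\end{equation}
Write $L^\beta=L_{i_1}\cdots L_{i_l}$ and $L^\alpha=L_{j_1}\cdots L_{j_l}$. Since $F$ is CR, we have $L^\beta\overline L^\alpha F=Q_{\beta\alpha}F$, where
\[
Q_{\beta\alpha}=\operatorname{ad}L_{i_1}\cdots\operatorname{ad}L_{i_l}\big(\overline L_{j_1}\cdots\overline L_{j_l}\big)
\]
has order at most $l$. Expand this by Leibniz' rule. A term in which some $\overline L_j$ receives no commutator has principal symbol zero at $\sigma$. So the symbol of order $l$ at $\sigma$ is $(-2)^l$ times the permanent of the matrix $(\mathcal L_\sigma(L_{i_a},L_{j_c}))_{a,c}$.

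Up to a positive factor, these permanents form the Gram matrix of the monomials in the $l$-th symmetric power of the span of the $L_i$, $i\in I$. That matrix is positive definite. Hence the symbol $q(x,\xi)$ of order $l$ of $\sum\gamma_\alpha\overline{\gamma_\beta}Q_{\beta\alpha}$ is nonzero at $(p,\sigma)$. It is H\"older continuous in $x$. By \eqref{ell} and \eqref{LP}, for $x_0$ near $p$,
\[
q(x_0,D)F_\lambda(x)=O(\lambda^{l-s-\ve})\qquad\text{when }|x-x_0|\le\lambda^{-1/2}.
\]
Choose $\tilde\psi$ equal to $1$ on $\operatorname{supp}\psi$ and supported near $\sigma$. We recover $F_\lambda$ from $q(x_0,D)F_\lambda$ by the multiplier $\tilde\psi(\xi/\lambda)/q(x_0,\xi)$. Its convolution kernel has $L^1$ norm $O(\lambda^{-l})$, and $L^1$ norm $O(\lambda^{-\infty})$ outside the ball of radius $\lambda^{-1/2}$. Thus $F_\lambda(x_0)=O(\lambda^{-s-\ve})$.
\end{proof}

By Theorem \ref{gain}, the supremum of the $s$ for which $F\in\Cc^s$ on $\Omega$ cannot be finite. This proves Theorem \ref{A}.

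\section{Proof of Theorem 2.3}

In this section $C$ depends only on $n$, and $C_m$ only on $n$ and $m$. The even integer $m$ is large in terms of $n$. Put $s=\frac m2+\frac14$ and
\[
K=m^{4n+4},\quad\epsilon=K^{-3m},\quad\kappa=3\log(1/\epsilon),\quad\lambda_q=K^{q+1},\quad a_q=\eta\lambda_q^{-s}.
\]
The number $\eta>0$ will be small in terms of $m$. Note that $\kappa\le Cm\log m$ and
\begin{equation}\label{sums}
a_j(\lambda_j/\lambda_q)^{s+1/4}=a_qK^{-(q-j)/4},\qquad\sum_{j\ge0}a_j\lambda_j^{m/2}\le\eta .
\end{equation}
Let $\e(z)=(\sqrt{m!/\alpha!}\,z^\alpha)_{|\alpha|=m}$, so that $\<\e(z),\e(y)\>=\<z,y\>^m$.

The map will be $F=(c\,\e+g,\ \sum_q(a_qB_q+f_q))$. Here $B_q$ is homogeneous of degree $\lambda_q$ with $|B_q|$ very close to $1$ on $S$. The correction $g$ absorbs all errors that have degree at most $m$ in the antiholomorphic variables. The corrections $f_q$ absorb the rest.

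\subsection{Kernels}

For a holomorphic polynomial map $f$, let $\|f\|=\sup_S|f|$. Its \emph{spectrum} is the set of degrees of its homogeneous parts. We have $|f(y)|\le\|f\||y|^{\deg f}$ for $|y|\ge1$. Let $dp$ be the invariant probability measure on $S$, and let $D_j=\binom{n+j}n$. For $f$ homogeneous of degree $j$, and for $z\in S$ and $t\ge1$,
\begin{equation}\label{rep}
f(z)=D_j\int_S\<z,p\>^jf(p)\,dp,\qquad\int_S|\<z,p\>|^t\,dp\le Ct^{-n}.
\end{equation}
Let $\dist(z,y)=\arccos\big(|\<z,y\>|/(|z||y|)\big)$ be the Fubini--Study distance. For $z,p\in S$ put
\[
\Sigma_z=\{y:\<z,y\>=1\}=z+z^\perp,\qquad\hat p=p/\<p,z\>\in\Sigma_z .
\]
Then $|\hat p|=|\<z,p\>|^{-1}$, and for $y\in\Sigma_z$,
\begin{equation}\label{gauss}
|y|=(1+|y-z|^2)^{1/2}=1/\cos\dist(z,y)\ge e^{\dist(z,y)^2/2}.
\end{equation}

A \emph{kernel} is a polynomial $E(z,y)$ in $z$ and $\bar y$. The monomial $z^\alpha\bar y^\beta$ has \emph{$y$-degree} $|\beta|$ and \emph{frequency} $|\alpha|-|\beta|$. We write $E\equiv E'$ if the two kernels agree for $z\in S$, $y\in\Sigma_z$. We put
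\[
\|E\|_\Lambda=\sup_{z\in S,\ y\in\Sigma_z}|E(z,y)|\,|y|^{-\Lambda}.
\]
This decreases with $\Lambda$ and bounds $|E(z,z)|$ on $S$. The kernel $\<f(z),g(y)\>$ is denoted by $\<f,g\>$. If $\deg g\le\Lambda$, then $\|\<f,g\>\|_\Lambda\le\|f\|\|g\|$.

A \emph{$(\lambda,A)$-representation} of a polynomial map $\phi$, with spectrum in an interval $I$, is a formula $\phi(z)=\int_S\varphi(z,p)\,dp$ with the following properties. The integrand is continuous in $p$. It is a polynomial in $z$ with spectrum in $I$, divisible by $\<z,p\>^\lambda$. Finally,
\[
|\varphi(z,p)|\le A\lambda^n|\<z,p\>|^\lambda\qquad(z,p\in S).
\]
If $\phi$ has spectrum in $[\lambda,\lambda']$ and homogeneous parts $\phi_{(j)}$, we use
\[
\varphi(z,p)=\sum_jD_j\<z,p\>^j\phi_{(j)}(p)
\]
unless another choice is stated. Since $D_j$ is a polynomial of degree $n$ in $j$, Bernstein's inequality and the Schwarz lemma on the line $\C p$ give $A=C(\lambda'/\lambda)^n\|\phi\|$.

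For a polynomial map $\psi$, for $z,p\in S$ and $y\in\Sigma_z$, let $\Delta\psi$ denote $\psi(y)$ minus the value at $y$ of the Taylor polynomial of degree $m$ of $\psi$ at $\hat p$. Cauchy's estimates give
\begin{equation}\label{cauchy}
|\Delta\psi|\le2\theta^{m+1}\sup_{|\tau|=1/\theta}|\psi(\hat p+\tau(y-\hat p))|,\qquad0<\theta\le\tfrac12 .
\end{equation}

\begin{lemma}\label{split}
Let $\deg\psi\le\mu$, $\mu\ge m$ and $\Lambda\ge8\mu$. Then
\begin{equation}\label{taylor}
|\Delta\psi|\le C\|\psi\|(\mu/\Lambda)^{s+1/4}|y|^\Lambda|\hat p|^{4m\Lambda}.
\end{equation}
Suppose also that $\phi$ has a $(\lambda,A)$-representation with spectrum in $I$, and that $\Lambda\le\lambda/(8m)$. Then
\[
\<\phi,\psi\>\equiv\<h,\e\>+R,\qquad R(z,y)=\int_S\<\varphi(z,p),\Delta\psi\>\,dp .
\]
Here $h$ is a polynomial map with spectrum in $I+[-\mu,m]$, and $R$ is a kernel of $y$-degree at most $\mu$ with frequencies in $I+[-\mu,0]$. Neither depends on $\Lambda$, and
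\[
\|h\|\le C_mA\|\psi\|\mu^{m/2},\qquad\|R\|_\Lambda\le CA\|\psi\|(\mu/\Lambda)^{s+1/4}.
\]
\end{lemma}

\begin{proof}
Write $\hat p=z+u$ and $y=z+v$. Put $\Lambda_0=m\Lambda/(m+1)$ and $\theta=(\mu/\Lambda_0)^{1/2}$. By Bernoulli's inequality, the supremum in \eqref{cauchy} is at most $\|\psi\|$ times
\[
\big(1+\theta^{-2}(2|u|+|v|)^2\big)^{\mu/2}\le\big(1+(1+\tfrac1m)|v|^2+4(m+1)|u|^2\big)^{\Lambda_0/2}\le|y|^\Lambda|\hat p|^{4m\Lambda}.
\]
This proves \eqref{taylor}. The bound on $R$ follows from \eqref{rep}.

The conjugate of the Taylor polynomial is a polynomial in $\bar y$ and $\bar p/\<z,p\>$, of total degree at most $\mu$. The factor $\<z,p\>^\lambda$ in $\varphi$ cancels its poles. So $P=\<\phi,\psi\>-R$ is a kernel of $y$-degree at most $m$, with frequencies in $I+[-\mu,0]$. Multiplying each monomial by a suitable power of $\<z,y\>$ gives $P\equiv\<h,\e\>$.

Cauchy's estimates on discs of radius $\mu^{-1/2}$ centered at $\hat p$ in $\Sigma_z$ bound the Taylor polynomial by $C_m\|\psi\|\mu^{m/2}|\hat p|^{2\mu+m}$ when $|v|\le1$. Since $2\mu+m\le\lambda/2$, we get $|P(z,z+v)|\le C_mA\|\psi\|\mu^{m/2}$ for $|v|\le1$. These values control $|h(z)|$, by unitary invariance and the equivalence of norms in finite dimensions.
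\end{proof}

\subsection{The blocks}

\begin{lemma}\label{blocks}
There are mutually orthogonal Hermitian spaces $V_0,V_1,V_2$ of dimension at most $C\kappa^n$, and homogeneous polynomial maps $B_q$ of degree $\lambda_q$ with values in $V_q:=V_{q\bmod3}$, such that for $z,p\in S$, $y\in\Sigma_z$ and $0\le j<q$,
\begin{align}
|\<B_q(p),B_q(y)\>-\<p,y\>^{\lambda_q}|&\le C\epsilon^3|y|^{2\lambda_q}|\hat p|^{\lambda_q/4},\label{B1}\\
|\<B_q(p),\Delta B_j\>|&\le C\epsilon^2K^{-(q-j)(s+1/8)}(|y||\hat p|)^{\lambda_q/4}.\label{B2}
\end{align}
In particular $|B_q|^2=1+O(\epsilon^3)$ on $S$.
\end{lemma}

\begin{proof}
Suppose that the $B_j$, $j<q$, have been constructed. Put $\lambda=\lambda_q$ and $r=(\kappa/\lambda)^{1/2}$. Choose a maximal $r$-separated set $\{p_i\}\subset S$ for $\dist$. Partition $S$ into measurable sets $Q_i$ lying within distance $r$ of $p_i$. For $R\ge1$, a ball of radius $Rr$ contains at most $CR^{2n}$ of the $p_i$.

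\medskip
\emph{Directions to avoid.} Fix $i$, and let $x'$ be the component of $x$ in $p_i^\perp$. For $j<q$ write
\[
B_j(x)=\sum_l\psi_{jl}(x),\qquad\psi_{jl}(x)=\<x,p_i\>^{\lambda_j-l}b_{jl}(x'),
\]
with $b_{jl}$ homogeneous of degree $l$. Cauchy's estimates give $|b_{jl}(x')|\le C(\lambda_j^{1/2}|x'|)^l$. For $1\le t\le60m$ put $w_t=\lfloor60m/t\rfloor$. Let $W_i$ be the span of the values of all $b_{jl}$ with
\[
t=q-j\le60m,\qquad m-w_t<l\le m+w_t .
\]
Then $\dim W_i\le Cm^{n-1}\sum_tw_t\le Cm^n\log m\le C\kappa^n$.

\medskip
\emph{Construction.} Let $\beta_i(x)\in L^2(Q_i)$ be the function $p\mapsto D_\lambda^{1/2}\<x,p\>^\lambda$. By \eqref{rep} and \eqref{gauss}, for $x,y\in S$ we have $|\beta_i(x)|\le1$ and
\[
\sum_i\<\beta_i(x),\beta_i(y)\>=\<x,y\>^\lambda,\qquad|\beta_i(x)|\le Ce^{-\lambda\dist(x,Q_i)^2/4}.
\]
Consequently
\begin{equation}\label{far}
\sum_i|\beta_i(x)|\le C,\qquad\sum_{\dist(x,p_i)\ge4r}|\beta_i(x)|\le Ce^{-\kappa}=C\epsilon^3 .
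\end{equation}

Let $L=\lceil10^4\kappa\rceil$. Let $P_i$ be the orthogonal projection onto the span of the Taylor coefficients of order at most $L$ of $u\mapsto\beta_i(p_i+u)$, $u\in p_i^\perp$. Its rank is at most $C\kappa^n$. The function $(1-P_i)\beta_i(p_i+u)$ vanishes to order $L$ at $0$, and is bounded by $e^{L/2}$ for $|u|^2\le L/\lambda$. By the Schwarz lemma,
\begin{equation}\label{trunc}
|(1-P_i)\beta_i(x)|\le e^{-L/2}\le\epsilon^3\qquad\text{if }x\in S,\ \dist(x,p_i)\le16r .
\end{equation}

Choose successively isometries $U_i$ from the range of $P_i$ into $V_q\cap W_i^\perp$, so that $U_i$ and $U_{i'}$ have orthogonal ranges whenever $i\ne i'$ and $\dist(p_i,p_{i'})\le20r$. Each choice must avoid at most $C\kappa^n$ dimensions. So this is possible with $\dim V_q\le C\kappa^n$, independently of $q$. Define
\[
B_q=\sum_iU_iP_i\beta_i .
\]

\emph{Proof of \eqref{B1}.} Let $x,y\in S$ with $\dist(x,y)\le6r$. By \eqref{far}, the indices with $\dist(p_i,x)\ge10r$ contribute $O(\epsilon^3)$ to $B_q(x)$ and $B_q(y)$. The remaining indices have orthogonal ranges, and \eqref{trunc} applies to them. Hence
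\[
\<B_q(x),B_q(y)\>=\<x,y\>^\lambda+O(\epsilon^3).
\]
In particular $\|B_q\|\le2$. By homogeneity, \eqref{B1} follows when $p$ and $y$ lie within $3r$ of $z$. Otherwise $(|y||\hat p|)^{\lambda/4}\ge\epsilon^{-3}$ by \eqref{gauss}, and \eqref{B1} is trivial.

\medskip
\emph{Proof of \eqref{B2}.} Put $t=q-j$. From \eqref{taylor} with $\Lambda=\lambda/(32m)$,
\begin{equation}\label{crude}
|\Delta B_j|\le K^{m-t(s+1/4)}(|y||\hat p|)^{\lambda/8}.
\end{equation}
This suffices if $t>60m$. It also suffices if $p$ or $y$ is at distance at least $4r$ from $z$, since then $(|y||\hat p|)^{\lambda/8}\ge\epsilon^{-3}$. In the remaining case, \eqref{far} and \eqref{crude} dispose of the indices with $\dist(p_i,p)\ge4r$.

At most $C$ indices are left, and they satisfy $\dist(p_i,z)\le8r$. Fix one. Since $U_i$ has range orthogonal to $W_i$, we need only estimate $\Delta\psi_{jl}$ for $l>m+w_t$ and for $l\le m-w_t$.

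Let $x=\hat p+\tau(y-\hat p)$ with $|\tau|\ge1$. Then $x-z\perp z$ and $|x-z|\le Cr|\tau|$. Therefore
\[
|x'|\le Cr|\tau|,\qquad|\<x,p_i\>|\le1+Cr^2|\tau| .
\]
With $\vartheta^2=\lambda_jr^2=\kappa K^{-t}$, this gives
\[
|\psi_{jl}(x)|\le Ce^{C\vartheta^2|\tau|}(C\vartheta|\tau|)^l .
\]
For $l>m+w_t$, use \eqref{cauchy} with $\theta=1/2$ to get $|\Delta\psi_{jl}|\le(C\vartheta)^l$. For $l\le m-w_t$, use it with $\theta=\vartheta^2$ to get $|\Delta\psi_{jl}|\le C^{m+1}\vartheta^{2m+2-l}$. The sum of all these terms is at most $(C\vartheta)^{m+1+w_t}$. Since $C^2\kappa\le K^{1/2}$ and $tw_t\ge30m$,
\[
(C\vartheta)^{m+1+w_t}\le K^{m-t(s+1/4)}K^{-tw_t/4}\le\epsilon^2K^{-t(s+1/4)}.\qedhere
\]
\end{proof}

Put $\Psi_q=\sum_{j\le q}a_jB_j$. For a kernel $E$ of $y$-degree at most $\lambda_q/2$, define
\begin{equation}\label{Tdef}
\T_qE(z)=D_{\lambda_q}\int_S\<z,p\>^{\lambda_q}E(z,\hat p)\,B_q(p)\,dp .
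\end{equation}
This is a polynomial map with values in $V_q$, and $\T_q1=B_q$. The next lemma says that $\T_q$ approximately inverts the pairing with $\Psi_q$.

\begin{lemma}\label{inv}
Let $E$ as above have frequencies in an interval $J$. Then $\T_qE$ has spectrum in $\lambda_q+J$, and
\begin{align}
\|\T_qE\|&\le C\big(\lambda_q/(\lambda_q-\Lambda)\big)^n\|E\|_\Lambda\qquad(0\le\Lambda\le\lambda_q-1),\label{T1}\\
\|\<\T_qE,B_q\>-E\|_{2\lambda_q}&\le C\epsilon^3\|E\|_{\lambda_q/2}.\label{T2}
\end{align}
Moreover $\<\T_qE,\Psi_q\>\equiv a_qE+\<h,\e\>+R$, where $h$ and $R$ depend linearly on $E$ and
\[
\|h\|\le C_m\eta\|E\|_{\lambda_q/2},\qquad\|R\|_{2\lambda_q}\le C\epsilon^2a_q\|E\|_{\lambda_q/2}.
\]
The spectrum of $h$ lies in $\lambda_q+J+[-\lambda_{q-1},m]$. The kernel $R$ has $y$-degree at most $\lambda_q$ and frequencies in $J+[0,\lambda_q]$.
\end{lemma}

\begin{proof}
Put $\lambda=\lambda_q$. The function $\widetilde E(z,p)=\<z,p\>^\lambda E(z,\hat p)$ arises from $E(z,p)$ by multiplying each monomial of $y$-degree $b$ by $\<z,p\>^{\lambda-b}$. So it is a kernel, homogeneous of degree $\lambda$ in $\bar p$ and divisible by $\<z,p\>^{\lambda/2}$. Also $\widetilde E\equiv E$, and
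\[
|\widetilde E(z,p)|\le\|E\|_\Lambda|\<z,p\>|^{\lambda-\Lambda}\qquad(z,p\in S).
\]
This gives the spectrum and \eqref{T1}. By \eqref{rep},
\[
D_\lambda\int_S\widetilde E(z,p)\<p,y\>^\lambda dp=\widetilde E(z,y),
\]
so \eqref{T2} follows from \eqref{B1}.

Formula \eqref{Tdef} is a $(\lambda/2,C\|E\|_{\lambda/2})$-representation. With it, apply Lemma \ref{split} to $\<\T_qE,a_jB_j\>$ for each $j<q$, but estimate the remainder by \eqref{B2}. The remainder has norm at most $C\epsilon^2a_qK^{-(q-j)/8}\|E\|_{\lambda/2}$. Now sum over $j$, using \eqref{sums} for $h$.
\end{proof}

\subsection{The iteration}

Let $\mathcal G$ be the set of sequences $(g_q)_{q\ge0}$ of polynomial maps into $\C^{D_m}$ such that $\|g_q\|\le\eta^{1/2}a_q$, the spectrum of $g_0$ lies in $[0,2\lambda_0]$, and the spectrum of $g_q$ lies in $[\lambda_{q-1},2\lambda_q]$ for $q\ge1$. This set is convex, and compact in the product topology.

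\begin{theorem}\label{iter}
Let $\eta$ be small in terms of $m$. For each $(g_q)\in\mathcal G$ there are polynomial maps $f_q,h_q$ and kernels $E_q$, depending continuously on $g_0,\dots,g_q$, with the following properties.
\begin{enumerate}
\item[(a)] $f_q$ has values in $V_q\oplus V_{q-1}$ and spectrum in $[(1-\frac1m)\lambda_q,(1+\frac1m)\lambda_q]$, and $\|f_q\|\le\epsilon a_q$.
\item[(b)] $h_q$ has spectrum in $[\lambda_{q-1}/2,3\lambda_q]$, and $\|h_q\|\le C_m\eta a_q$.
\item[(c)] The $y$-degree of $E_q$ and the absolute values of its frequencies are at most $4\lambda_q$, and $\|E_q\|_{4\lambda_q}\le\epsilon a_{q+1}^2/K$.
\item[(d)] At each $z\in S$,
\[
\Big|\sum_{j\le q}(a_jB_j+f_j)\Big|^2+\Big|\sum_{j\le q}g_j\Big|^2=\sum_{j\le q}\big(a_j^2+2\re\<h_j,\e\>\big)+\re E_q(z,z).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $q$, with $E_{-1}=0$.

\medskip
\emph{Definition of $f_q$.} For $j\le q-2$, apply Lemma \ref{split} to $\<a_qB_q,f_j\>$ with $\lambda=\lambda_q$ and $\mu=(1+\frac1m)\lambda_j$. Let $R_q$ be the sum of the remainders. It has $y$-degree at most $2\lambda_{q-2}$ and frequencies in $[\lambda_q-2\lambda_{q-2},\lambda_q]$. By (a) and \eqref{sums},
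\begin{equation}\label{Rq}
\|R_q\|_\Lambda\le C\epsilon a_qa_{q-1}K^{-1/4}(\lambda_{q-1}/\Lambda)^{s+1/4},\qquad\lambda_{q-1}/2\le\Lambda\le\lambda_{q-1}.
\end{equation}
Define $f_q=f_q'+f_q''$, where
\[
f_q'=-\frac{\T_qE_{q-1}}{2a_q},\qquad f_q''=-\frac{\T_{q-1}R_q}{a_{q-1}},
\]
with $f_q''=0$ for $q\le1$. By (c) and \eqref{T1}, $\|f_q'\|\le C\epsilon a_q/K$. By \eqref{T1} and \eqref{Rq} with $\Lambda=(1-\frac1m)\lambda_{q-1}$,
\[
\|f_q''\|\le Cm^nK^{-1/4}\epsilon a_q=C\epsilon a_q/m .
\]
Both spectra lie within $4\lambda_{q-1}$ of $\lambda_q$. This proves (a).

\medskip
\emph{The increment.} Because the $V_i$ are orthogonal, $B_q$ is orthogonal to $f_q''$ and to $f_{q-1}$. So in passing from $q-1$ to $q$, the left side of (d) increases by the real part, at $y=z$, of $X_1+\dots+X_4$, where
\begin{align*}
X_1&=2\<a_qB_q+f_q',\Psi_q\>-a_q^2\<B_q,B_q\>,\\
X_2&=2\<f_q'',\Psi_{q-1}\>+2\sum_{j\le q-2}\<a_qB_q,f_j\>,\\
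X_3&=\<f_q,f_q\>+2\sum_{j<q}\<f_q,f_j\>,\qquad X_4=\<g_q,g_q\>+2\sum_{j<q}\<g_q,g_j\>.
\end{align*}
We show that, up to terms $\<h,\e\>$ with $\|h\|\le C_m\eta a_q$ and remainders of norm $\|\cdot\|_{4\lambda_q}$ at most $\frac14K^m\epsilon^2a_q^2$, these four kernels equal $a_q^2-E_{q-1}$, $0$, $0$ and $0$.

For $X_1$, note that $a_qB_q+f_q'=\T_q(a_q-E_{q-1}/(2a_q))$. Apply Lemma \ref{inv}, and apply \eqref{T2} with $E=1$. The remainder is at most $C\epsilon^2a_q^2$.

For $X_2$, the sum contributes $2R_q$ by definition, and the first term contributes $-2R_q$ by Lemma \ref{inv}. By \eqref{Rq},
\[
\|R_q\|_{\lambda_{q-1}/2}\le C2^m\epsilon a_qa_{q-1}\le a_q^2 .
\]
So the remainder is again at most $C\epsilon^2a_q^2$.

For $X_3$, the first term is at most $\epsilon^2a_q^2$. To the others apply Lemma \ref{split} with $\lambda=\lambda_q/2$, $\mu=2\lambda_j$ and $\Lambda=\lambda_q/(16m)$. By \eqref{sums}, the remainders add up to at most $C(32m)^{s+1/4}\epsilon^2a_q^2$.

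For $X_4$, the terms with $j\ge q-1$ are at most $C_m\eta a_q^2$. To the others apply Lemma \ref{split} with $\lambda=\lambda_{q-1}$, $\mu=2\lambda_j$ and $\Lambda=\lambda_{q-1}/(8m)$. The remainders add up to at most $C_m\eta a_q^2$. We require $C_m\eta\le\epsilon^2$.

In each case the bound on $h$ follows from the lemma used and \eqref{sums}. Collecting terms,
\[
X_1+\dots+X_4\equiv a_q^2-E_{q-1}+2\<h_q,\e\>+E_q,\qquad\|E_q\|_{4\lambda_q}\le K^m\epsilon^2a_q^2 .
\]
This gives (d). Since $a_q^2=K^{m+1/2}a_{q+1}^2$ and $\epsilon=K^{-3m}$, it also gives the estimate in (c). The assertions about spectra, degrees and frequencies follow from those in Lemmas \ref{split} and \ref{inv}. Every operation used is real linear or real bilinear, so the dependence on the $g_j$ is continuous.
\end{proof}

\noindent\textbf{End of the proof of Theorem 2.3.} Put $c=(1-\sum a_q^2)^{1/2}$. Let $\Pi_q$ multiply the homogeneous part of degree $j$ by $\min(1,(2-j/\lambda_q)_+)$, and let $\Pi_{-1}=0$. These are de la Vall\'ee Poussin means, so they have norm at most $3$. Given $(g_q)\in\mathcal G$, set
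\[
\tilde g_q=-c^{-1}(\Pi_q-\Pi_{q-1})\sum_jh_j .
\]
By (b), only the terms with $|j-q|\le1$ contribute, and $\|\tilde g_q\|\le C_m\eta a_q$. For small $\eta$ we thus obtain a continuous map of $\mathcal G$ into itself. The Schauder--Tychonoff theorem gives a fixed point, for which $g:=\sum g_q=-c^{-1}\sum h_q$.

Put $\phi_q=a_qB_q+f_q$ and $\Phi=\sum\phi_q$. Letting $q\to\infty$ in (d) gives
\[
|\Phi|^2+|g|^2=1-c^2-2c\re\<g,\e\>\qquad\text{on }S .
\]
Hence $F=(c\,\e+g,\Phi)$ has $|F|=1$ on $S$. It has at most $D_m+C\kappa^n\le C(m\log m)^n$ components, and we append zeros to reach any larger $N$.

The maps $g_q$ and $\phi_q$ have degree at most $2\lambda_q$ and norm at most $3\eta\lambda_q^{-s}$. By Bernstein's inequality, $F\in C^s(\overline{\B^{n+1}})$. For small $\eta$ it is $C^1$-close to $(\e,0)$, so it is an immersion on $S$. Being nonconstant, it is a proper map into $\B^N$.

Finally, suppose that $\Phi$ is $C^{s'}$ near $p\in S$. Choose $\psi\in C_0^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. By (a), $\phi_q(p)$ is the value at $\theta=0$ of $\psi(D_\theta/\lambda_q)\Phi(e^{i\theta}p)$. So it is $O(\lambda_q^{-s'})$. But $|\phi_q(p)|\ge a_q/2$, and therefore $s'\le s$. \qed

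\section{Proof of Theorem 2.5}

We construct a CR map $u:S\to\C^{n+1}$ with one singular point, such that $|u|^2$ is smooth. Let $o=(1,0,\dots,0)$ and $\omega(z)=|1-z_1|$. Fix $j\ge r+2$. For small $d>0$, choose $p\in S$ with $\omega(p)=d$, and put $\delta=d^j$ and $a=(1-\delta)p$. Let $\varphi$ be the involutive automorphism of the ball that exchanges $a$ and $0$. Define
\[
h(z)=\exp\big(-(d/(1-z_1))^{1/2}\big),\qquad u_j=\delta^{r+3/2}h\varphi .
\]
The function $h$ is smooth on the closed ball and flat at $o$. It satisfies $|h(p)|\ge1/e$ and $|\partial^\gamma h|\le C_\gamma\max(\omega,d)^{-|\gamma|}$.

The map $\varphi$ is an affine map with bounded coefficients divided by $1-\<z,a\>$, and $|1-\<z,a\>|\ge\delta$. The triangle inequality for $|1-\<z,w\>|^{1/2}$ gives $|1-\<z,a\>|\ge\omega/4$ when $\omega\ge8d$. Hence, with constants independent of $d$,
\[
|\partial^\gamma(h\varphi)|\le C_\gamma\min\big(\delta^{-1},(8/\omega)^j\big)^{|\gamma|+1}.
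\]
Let $T$ generate the rotations $z\mapsto e^{i\theta}z$. As $d\to0$, the following hold on $S$.
\begin{enumerate}
\item $u_j\to0$ in $C^r$, and in $C^j$ on compact sets not containing $o$.
\item $|u_j|^2=\delta^{2r+3}|h|^2\to0$ in $C^j$.
\item $\<u_j,v\>\to0$ in $C^j$ for every fixed smooth $v$ that is flat at $o$.
\item $|T^{r+2}u_j(p)|\to\infty$.
\end{enumerate}
The first three follow from the bounds above. For the fourth, note that $|T^l\varphi(p)|$ is comparable to $\delta^{-l}$, while $T^lh=O(d^{-l})$ and $\delta/d\to0$.

Choose $d=d_j$ and $p=p_j$ successively for $j\ge r+2$, with $d_j\downarrow0$ so fast that the following hold. The norms in 1--3 are at most $\eta2^{-j}$, where $v=v_j=\sum_{i<j}u_i$ and the compact set is $\{\omega\ge d_{j-1}\}$ (with $d_{r+1}=1$). Also $|T^{r+2}(v_j+u_j)(p_j)|\ge j$.

Then $u=\sum u_j$ is CR, of class $C^r$, and smooth away from $o$. It is not $C^{r+2}$ near $o$, because $p_j\to o$ and $|T^{r+2}u(p_j)|\to\infty$. However,
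\[
|u|^2=\sum_j\big(|u_j|^2+2\re\<u_j,v_j\>\big)
\]
is smooth, with $C^2$ norm $O(\eta)$. Extend it to a real function $\tau\in C_0^\infty(\C^{n+1})$ with $C^2$ norm $O(\eta)$. For small $\eta$ the hypersurface
\[
M'=\{(z,w)\in\C^{n+1}\times\C^{n+1}:|z|^2+|w|^2=1+\tau(z)\}
\]
is strongly convex, and $F(z)=(z,u(z))$ is the required embedding. \qed

\section{Appendix}
\subsection{On real analytic hypersurfaces}

For smooth CR mappings between real analytic strongly pseudoconvex hypersurfaces, [Fr1] gives analyticity on a dense open set. Analyticity at every point is known for spherical targets [Mi] and in low codimension [PS]. The general case follows by combining the convergence theorem of Lamel and Mir [LM1] with the local Hopf lemma of Baouendi and Rothschild [BR]. We have not found this deduction in the literature. It shows that the dense open set in Corollary \ref{cor} consists of points of analyticity when the hypersurfaces are real analytic.

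\begin{theorem}
Let $M\subset\C^{n+1}$ and $M'\subset\C^{n+k}$ be real analytic strongly pseudoconvex hypersurfaces. A CR mapping $F:M\to M'$ that is $C^\infty$ near $p$ extends holomorphically to a neighborhood of $p$.
\end{theorem}

\begin{proof}
By Lewy's theorem, $F$ extends holomorphically to the pseudoconvex side, smoothly up to $M$. Its Taylor series at $p$ is a formal holomorphic map sending $M$ into $M'$. The theorem of [LM1] states that every such formal map converges. Call its sum $G$. Then $G(M)\subset M'$ near $p$, and $F-G$ is flat at $p$.

After a holomorphic change of coordinates, $M'$ has a real analytic strongly convex defining function $\rho$. Since $\rho(F)=\rho(G)=0$ on $M$, there is $c>0$ such that
\[
-\re\big(\rho_Z(G,\overline G)\cdot(F-G)\big)\ge c|F-G|^2\qquad\text{on $M$ near $p$}.
\]

Let $\gamma$ be a real analytic curve in $M$ with $\gamma(0)=p$, transverse to the complex tangent space. Orient it so that its complexification maps a small upper half-disc into the pseudoconvex side. Along $\gamma$ the vector $\rho_Z(G,\overline G)$ is real analytic. So $-\rho_Z(G,\overline G)\cdot(F-G)$ extends from $\gamma$ to a function $f$ that is holomorphic on the half-disc, smooth up to the diameter, and flat at $0$. On the diameter, $u=\re f\ge0$.

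We recall the argument for the local Hopf lemma. By the Schwarz reflection principle,
\[
f(\zeta)-\frac1{\pi i}\int_{-\delta}^\delta\frac{u(t)\,dt}{t-\zeta}
\]
extends holomorphically across $0$. Since $f$ is flat, its Taylor coefficients give $\int_{-\delta}^\delta u(t)t^{-2j}dt\le C^j$ for all $j\ge1$. As $u\ge0$, this forces $u=0$ near $0$.

Thus $F=G$ on an arc of $\gamma$, hence on the whole half-disc and its diameter. Let $\gamma$ run through the straight segments through $p$ in an analytic chart, with directions in a small open set. The half-discs can be taken of uniform size, and the segments fill an open subset of $M$. By uniqueness, $F=G$ near $p$.
\end{proof}

\begin{thebibliography}{HJX}
\bibitem[BR]{BR} M. S. Baouendi and L. P. Rothschild, A local Hopf lemma and unique continuation for harmonic functions, Internat. Math. Res. Notices (1993).
\bibitem[BX1]{BX1} S. Berhanu and M. Xiao, On the $C^\infty$ version of the reflection principle for mappings between CR manifolds, Amer. J. Math. 137 (2015).
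\bibitem[BX2]{BX2} S. Berhanu and M. Xiao, On the regularity of CR mappings between CR manifolds of hypersurface type, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[Bo]{Bo} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\bibitem[CD]{CD} D. Catlin and J. P. D'Angelo, A stabilization theorem for Hermitian forms and applications to holomorphic mappings, Math. Res. Lett. 3 (1996).
\bibitem[Do]{Do} A. Dor, Proper holomorphic maps between balls in one co-dimension, Ark. Mat. 28 (1990).
\bibitem[Fr1]{Fr1} F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, Invent. Math. 95 (1989).
\bibitem[Fr2]{Fr2} F. Forstneri\v c, Embedding strictly pseudoconvex domains into balls, Trans. Amer. Math. Soc. 295 (1986).
\bibitem[GL]{GL} J. Greilhuber and B. Lamel, Regularity of CR maps into uniformly pseudoconvex hypersurfaces and applications to proper holomorphic maps, arXiv:2302.14016.
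\bibitem[Ha]{Ha} M. Hakim, Applications holomorphes propres continues de domaines strictement pseudoconvexes de $\C^n$ dans la boule unit\'e de $\C^{n+1}$, Duke Math. J. 60 (1990).
\bibitem[Hu1]{Hu1} X. Huang, On the mapping problem for algebraic real hypersurfaces in the complex spaces of different dimensions, Ann. Inst. Fourier 44 (1994).
\bibitem[Hu2]{Hu2} X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, J. Differential Geom. 51 (1999).
\bibitem[HJX]{HJX} X. Huang, S. Ji and D. Xu, Several results for holomorphic mappings from $\B^n$ into $\B^N$, Contemp. Math. 368 (2005).
\bibitem[La]{La} B. Lamel, A $C^\infty$-regularity theorem for nondegenerate CR mappings, Monatsh. Math. 142 (2004).
\bibitem[LM1]{LM1} B. Lamel and N. Mir, Convergence of formal CR mappings into strongly pseudoconvex Cauchy--Riemann manifolds, Invent. Math. 210 (2017).
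\bibitem[LM2]{LM2} B. Lamel and N. Mir, On the $C^\infty$ regularity of CR mappings of positive codimension, Adv. Math. 335 (2018).
\bibitem[LM3]{LM3} B. Lamel and N. Mir, Regularity of CR mappings of abstract CR structures, Internat. J. Math. 31 (2020).
\bibitem[Lo]{Lo} E. L\o w, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls, Math. Z. 190 (1985).
\bibitem[Mi]{Mi} N. Mir, Analytic regularity of CR maps into spheres, Math. Res. Lett. 10 (2003).
\bibitem[Na]{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
\bibitem[PS]{PS} S. Pinchuk and A. Sukhov, Extension of CR maps of positive codimension, Proc. Steklov Inst. Math. 253 (2006).
\bibitem[St]{St} E. M. Stein, Singular integrals and estimates for the Cauchy--Riemann equations, Bull. Amer. Math. Soc. 79 (1973).
\bibitem[Ste]{Ste} B. Stens\o nes, Proper maps which are Lipschitz $\alpha$ up to the boundary, J. Geom. Anal. 6 (1996).
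\end{thebibliography}

\end{document}
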